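\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\U}{\mathbb U}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\E}{\mathbf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\fG}{\mathfrak G}

\begin{document}

\title[Sharp finiteness theorems]{Sharp finiteness theorems for semiconjugate rational functions and decompositions of iterates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a rational function of degree $d\geq2$ that is neither a Latt\`es map nor conjugate to $z^{\pm d}$ or $\pm T_d$. Pakovich proved that the equation $A\circ X=X\circ B$ has finitely many solutions up to the changes $X\to\mu\circ X\circ B^{\circ k}$. We show that one finite list of solutions serves for all iterates of $B$ at once, and that its members have degree $O(d^{\log_2d-1})$. This is optimal up to the implied constant. The main step extends a theorem of Zieve and M\"uller from polynomials to rational functions: every decomposition of an iterate of $B$ comes from a decomposition of $B^{\circ k}$ with $k\leq\log_2d+O(1)$. For large $d$ we obtain the sharp bound $k\leq\log_2d$. As an application, we obtain a sharp bound for the number of functions commuting with iterates of $B$.
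\end{abstract}

\maketitle

\section{Introduction}

Rational solutions of the functional equation
\begin{equation}\label{semi}
A\circ X=X\circ B
\end{equation}
describe the factors of the dynamical system defined by $B$. The case $A=B$ is the classical problem of commuting functions, studied by Fatou, Julia, and Ritt \cite{Ri}. The general case governs invariant curves for endomorphisms of $(\CP)^2$ (see \cite{MS}, \cite{inv}). Throughout, $B$ has degree $d\geq2$, $X$ is non-constant, and $\mu$ denotes a M\"obius transformation. Latt\`es maps and the conjugates of $z^{\pm d}$ and $\pm T_d$ are called \emph{special}.

Pakovich proved in \cite{fin} that for non-special $B$ there are finitely many functions $X_1,\dots,X_r$ such that every $X$ satisfying \eqref{semi} for some $A$ has the form
\begin{equation}\label{form}
X=\mu\circ X_j\circ B^{\circ k},\qquad 1\leq j\leq r,\quad k\geq0.
\end{equation}
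His proof bounds $r$ in terms of $d$ and gives
\[
\deg X_j\leq\max\{60,2d\}\,d^{(\sigma_0(d)-2)(12\log_2d+11)},
\]
where $\sigma_0(d)$ is the number of divisors of $d$. Applied to $B^{\circ n}$, these bounds grow with $n$. Our main result removes the dependence on $n$ and gives the true order of the degrees.

\begin{theorem}\label{main1}
There is an absolute constant $C$ with the following property. For every non-special $B$ of degree $d\geq2$ there are rational functions $X_1,\dots,X_r$ such that $X$ satisfies
\begin{equation}\label{semin}
A\circ X=X\circ B^{\circ n}
\end{equation}
for some rational function $A$ and some $n\geq1$ if and only if $X$ has the form \eqref{form}. Moreover,
\[
\deg X_j\leq C\,d^{\,\log_2d-1},\qquad r\leq\exp(C\log^4d).
\]
For every $d=2^m\geq4$ there is a non-special $B$ of degree $d$ for which functions $X_j$ of degree $d^{\,\log_2d-1}$ are needed already for $n=1$.
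\end{theorem}

Every decomposition $B^{\circ n}=V\circ U$ gives a solution $X=U$ of \eqref{semin}. So Theorem \ref{main1} requires control over the decompositions of all iterates of $B$. This is provided by our second result.

\begin{theorem}\label{main2}
Let $B$ be a non-special rational function of degree $d\geq2$, and let $B^{\circ n}=V\circ U$. Then
\[
V=B^{\circ i}\circ V',\qquad U=U'\circ B^{\circ j},\qquad V'\circ U'=B^{\circ k}
\]
for some rational functions $U',V'$ and integers $i,j,k\geq0$ with $k\leq\log_2d+928$. If $d\geq d_0$, where $d_0$ is an absolute constant, one can take
\[
k\leq\log_2d.
\]
For every $d=2^m\geq4$ there are decompositions that require $k\geq\log_2d$.
\end{theorem}

For polynomials, this is the theorem of Zieve and M\"uller \cite[Theorem 1.4, Remark 4.13]{ZM}, who obtained $k\leq\log_2(d+2)$, and $k\leq\log_2d$ for $d\neq6$. Their proof relies on Ritt's theory of polynomial decompositions. Pakovich \cite{tame} bounded $k$ in terms of $d$ for \emph{tame} rational functions, those for which the diagonal is the only component of genus at most one of the curve $B(x)=B(y)$. He also predicted there that a bound exists for all non-special functions. Theorem \ref{main2} confirms this. Some exception for small $d$ is unavoidable: a rational function of degree two can require $k=3$ (Example \ref{ex2}).

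Finally, we consider commuting functions.

\begin{theorem}\label{main3}
Let $B$ be a non-special rational function of degree $d\geq2$. Then there are rational functions $X_1,\dots,X_s$ with
\[
s\leq\max\{60\log_2d,\ 2d-2\}
\]
such that the functions commuting with some iterate of $B$ are exactly the functions $X_j\circ B^{\circ k}$, $k\geq0$. For every $d\geq256$ this bound is attained.
\end{theorem}

For functions commuting with $B$ itself, a bound in terms of $d$ was given in \cite{fin}, and the finite group formed by such functions modulo iterates was introduced in \cite{rev}. For all iterates at once, finiteness was proved by Beaumont \cite{Be}, by a method that gives no effective bounds.

The constants $C$ and $d_0$ are effective but very large. We do not claim that the bound for $r$ in Theorem \ref{main1} is of the right order.

Our starting point is that, by the Riemann--Hurwitz formula, the ramification of a long composition is nearly determined by any left factor of large degree. Pakovich used this observation in \cite{sym}. We turn it into a pseudometric on a generic fiber, in which the blocks of every decomposition are small. The key estimate says that for non-special $B$ a small ball meets only $O(d)$ blocks. It is deduced from Watkins' theorem on the connectivity of vertex-transitive graphs.

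In the second section, we define the pseudometric and collect auxiliary facts. In the third, we prove the key estimate. In the fourth, we apply it to the lattice of factors of iterates and get the bound $\log_2d+928$. In the fifth, we describe this lattice explicitly when the bound is nearly attained, which removes the additive constant. The sixth section contains the proofs of the three theorems and the examples.

\section{Special functions and monodromy}

\subsection{Special functions}
We use the orbifold terminology of \cite[Section 2]{fin} and the following facts (see \cite{Mi} and \cite[Section 2.4]{fin}). A function $F$ is special if and only if it is a covering self-map of an orbifold defined on the complement of the exceptional set of $F$. If one function is an iterate of another, or is semiconjugate to it, then both are special or neither is. Every cycle of a special function is repelling or lies in the exceptional set. We put $Z_k=\frac12(z^k+z^{-k})$, and write $\U_k$ for the group of $k$th roots of unity.

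For a function $\nu:\CP\to\mathbb N\cup\{\infty\}$ equal to $1$ off a finite set, put $\chi(\nu)=2-\sum_u(1-1/\nu(u))$.

\begin{lemma}\label{euler}
If $\nu$ takes values in $\{1,\dots,6,\infty\}$ and $\chi(\min\{\nu,7\})>-1/42$, then $\chi(\nu)\geq0$.
\end{lemma}

\begin{proof}
No orbifold on the sphere has Euler characteristic strictly between $-1/42$ and $0$. Hence $\chi(\min\{\nu,7\})\geq0$. If the value $7$ occurs, then either there are at most two singular points or the signature is $\{2,2,7\}$. In both cases $\chi(\nu)\geq0$.
\end{proof}

For $F$ of degree $d$, put $\lambda_k(w)=d^{-k}\#(F^{\circ k})^{-1}(w)$. This number does not increase with $k$, and the Riemann--Hurwitz formula gives
\begin{equation}\label{rhl}
\sum_w(1-\lambda_k(w))=2-2d^{-k}.
\end{equation}
The next lemma says that a function close to an orbifold covering is special.

\begin{lemma}\label{gap}
Let $F$ have degree $d\geq2$, let $n\geq12$, and let $\lambda:\CP\to\frac1{60}\Z$ be equal to $1$ off a finite set. Put
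\[
\Delta(w)=d^{-n}\sum_{F^{\circ n}(\xi)=w}\bigl|1-\lambda(w)\deg_\xi F^{\circ n}\bigr|.
\]
If $\Delta(w)\leq d^{-9}$ for all $w$, then $F$ is special.
\end{lemma}

\begin{proof}
Clearly,
\begin{equation}\label{del}
|\lambda_n(w)-\lambda(w)|\leq\Delta(w).
\end{equation}
Let $w=F(w')$. Keeping in $\Delta(w)$ only the points $\xi$ with $F^{\circ(n-1)}(\xi)=w'$, we get $|\lambda_{n-1}(w')-\lambda(w)\deg_{w'}F|\leq d\Delta(w)$. By \eqref{rhl}, $|\lambda_{n-1}(w')-\lambda_n(w')|\leq2d^{1-n}$. Thus
\[
|\lambda(w')-\lambda(w)\deg_{w'}F|\leq(d+1)d^{-9}+2d^{-11}<1/60,
\]
and so $\lambda(w')=\lambda(F(w'))\deg_{w'}F$ for all $w'$. An exceptional point is periodic and critical, so $\lambda$ vanishes there. Any other point $w$ has an iterated preimage where $\lambda=1$, so $1/\lambda(w)\in\mathbb N$. Hence $F$ is a covering self-map of the orbifold with ramification function $1/\lambda$.
\end{proof}

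\subsection{A pseudometric on a fiber}
Let $\Omega$ be a generic fiber of a rational function $\Phi$, and $G$ the monodromy group acting on $\Omega$. For $z\in\CP$, fix an element $g_z\in G$ given by a small loop around $z$. A decomposition $\Phi=\Theta\circ Y$ corresponds to the intermediate field $L=\C(Y)$, and to a $G$-invariant partition of $\Omega$ into $\deg\Theta$ classes, which we call \emph{$L$-blocks}. We call $Y$ a \emph{right factor} of $\Phi$.

For two intermediate fields $L,L'$, each $L$-block meets exactly $[LL':L]$ of the $L'$-blocks, and the non-empty intersections are the $LL'$-blocks. The $(L\cap L')$-blocks are the classes of the equivalence relation generated by the two partitions. If $\deg\Phi=D$, a subgroup containing a point stabilizer is generated by it and at most $\log_2D$ of its cosets. Hence there are at most $D^{\log_2D}$ intermediate fields.

For a point or a block $v$, let $m_z(v)$ be the length of its $g_z$-cycle. The cycles on the set of $L$-blocks correspond to the points of $\Theta^{-1}(z)$, and their lengths are the local degrees of $\Theta$. Writing $\E$ for the average, here over all $L$-blocks, we have
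\begin{equation}\label{rh}
\sum_z\E_v\bigl(1-1/m_z(v)\bigr)=2-2/\deg\Theta.
\end{equation}
We define a $G$-invariant pseudometric on $\Omega$ by
\[
\delta(x,y)=\sum_z\E_{g\in G}\left|\frac1{m_z(gx)}-\frac1{m_z(gy)}\right|.
\]

\begin{lemma}\label{diam}
Every $L$-block has diameter at most $4/\deg\Theta$.
\end{lemma}

\begin{proof}
Let $x$ lie in the block $v$. Then $m_z(gv)$ divides $m_z(gx)$, and \eqref{rh} for $\Theta$ and for $\Phi$ gives
\[
\sum_z\E_g\left|\frac1{m_z(gv)}-\frac1{m_z(gx)}\right|=\frac2{\deg\Theta}-\frac2{\deg\Phi}.
\]
Now apply the triangle inequality to two points of $v$.
\end{proof}

\subsection{Vertex-transitive graphs}
By a theorem of Watkins \cite{Wa} (see \cite[Theorem 3.4.2]{GR}), a finite connected vertex-transitive graph of valency $e\geq2$ has vertex connectivity at least $2(e+1)/3$. By Menger's theorem, any two of its vertices are then joined by that many internally disjoint paths. This gives the following.

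\begin{lemma}\label{wat}
If deleting $i$ vertices and $j$ edges disconnects such a graph, then $i+j\geq2e/3$.
\end{lemma}

\section{Small balls meet few blocks}

In this section, we prove the estimate on which the rest of the paper depends.

\begin{theorem}\label{key}
Let $F$ be a non-special function of degree $d\geq2$, let $\Theta$ have degree $t\geq1$, and let $\Phi=\Theta\circ F^{\circ n}$ with $n\geq12$. Then every closed ball of radius $d^{-12}/t$ in $\Omega$ meets at most $2^{10}d$ of the $t$ blocks of this decomposition.
\end{theorem}

\begin{proof}
Call two points \emph{close} if their distance is at most $d^{-12}/t$. Let $N(y)$ be the set of blocks containing a point close to $y$. Its cardinality $e_0$ does not depend on $y$. Assuming $e_0>2^{10}d$, we show that $F$ is special.

\smallskip\noindent\emph{Step 1: the basic inequality.}
Join two distinct blocks by an edge if they contain close points. The resulting graph is vertex-transitive under $G$, of valency $e\geq e_0-1\geq2^{10}d$. Its components define a decomposition $\Theta=\Theta'\circ\theta$ with $T=\deg\theta>e$. Let $H$ be the set of critical values of $F^{\circ12}$. Then $\#H\leq24d<e/42$, and \eqref{rhl} gives
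\begin{equation}\label{light}
\sum_{w\notin H}(1-\lambda_n(w))\leq2d^{-12}.
\end{equation}

Let $u\in\CP$, $z=\Theta'(u)$, and $b=\deg_u\Theta'$. The point $u$ corresponds to a $g_z$-cycle of $b$ components of the graph. Choose one of them, and let $\Omega_u$ be the union of its blocks. For a point $x$ of a block $v\subset\Omega_u$, put
\[
p_u(x)=p_u(v)=m_z(v)/b,\qquad f_u(x)=b/m_z(x)\leq1/p_u(x).
\]
Each $w\in\theta^{-1}(u)$ corresponds to $\deg_w\theta$ blocks $v\subset\Omega_u$, and for them $p_u(v)=\deg_w\theta$. In each such block, a point $\xi$ with $F^{\circ n}(\xi)=w$ corresponds to $\deg_\xi F^{\circ n}$ points $x$, and for them $1/f_u(x)=p_u(v)\deg_\xi F^{\circ n}$. We call these blocks \emph{heavy} if $w\in H$, and \emph{light} otherwise.

Let $\pi$ be any $G$-invariant measure of total mass $t$ on the set of ordered pairs of close points. Its marginals give every point the mass $d^{-n}$. Close points lie in the same component, and the $b$ components of a cycle contribute equally to the sum defining $\delta$. Hence
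\[
\sum_u\int_{\Omega_u\times\Omega_u}|f_u(x)-f_u(y)|\,d\pi=\int\delta\,d\pi\leq d^{-12}.
\]
The sum of $d^{-n}(1/p_u(x)-f_u(x))$ over the points of all blocks corresponding to $w$ equals $1-\lambda_n(w)$. Let $\Pi_u$ be the set of pairs $(x,y)\in\Omega_u\times\Omega_u$ with $x$ in a light block. By \eqref{light},
\begin{equation}\label{basic}
\sum_u\int_{\Pi_u}\left|\frac1{p_u(x)}-f_u(y)\right|d\pi\leq\eta:=3d^{-12}.
\end{equation}
Let $\nu(u)$ be the minimum of $p_u$ over the light blocks of $\Omega_u$, provided that this minimum exists and is at most $6$. Otherwise put $\nu(u)=\infty$.

\smallskip\noindent\emph{Step 2: if $\nu(u)<\infty$, then $p_u\leq\nu(u)$ on $\Omega_u$.}
For each $G$-orbit of ordered edges, choose a close pair over one of its edges. Averaging over $G$, we obtain a measure $\pi$ that gives every ordered edge the mass $1/e$. Let $S$ be the set of light blocks with $p_u=\nu(u)$. An edge from $S$ to a block with $p_u>\nu(u)$ contributes at least $1/(42e)$ to \eqref{basic}, since $1/\nu-1/(\nu+1)\geq1/42$ for $\nu\leq6$. So there are at most $42\eta e<e/2$ such edges. There are also at most $6\#H<e/7$ heavy blocks with $p_u\leq\nu(u)$. If some block had $p_u>\nu(u)$, then deleting these edges and blocks would separate it from $S$. Since $1/2+1/7<2/3$, this contradicts Lemma \ref{wat}.

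\smallskip\noindent\emph{Step 3: the points with $\nu(u)<\infty$.}
Put $\lambda(w)=\deg_w\theta/\nu(\theta(w))$. This function takes values in $\frac1{60}\Z$ and equals $1$ off a finite set. Define $\Delta$ as in Lemma \ref{gap}.

Now choose $\pi$ as follows. For each $y$ and each $v\in N(y)$, spread the mass $d^{-n}/e_0$ evenly over the close pairs $(x,y)$ with $x\in v$. If $\nu(u)<\infty$, then by Step 2 all light blocks of $\Omega_u$ have $p_u=\nu(u)$, and at most $6\#H<e_0/2$ blocks are heavy. So for $y\in\Omega_u$ at least half of the blocks in $N(y)$ are light, and \eqref{basic} yields
\begin{equation}\label{low}
\sum_{\lambda(w)\neq0}\Delta(w)=\sum_{\nu(u)<\infty}\ \sum_{y\in\Omega_u}d^{-n}\left|\frac1{\nu(u)}-f_u(y)\right|\leq2\eta.
\end{equation}

\smallskip\noindent\emph{Step 4: the remaining points.}
Put $\nu'=\min\{\nu,7\}$. At every point of $\theta^{-1}(u)\setminus H$, the local degree of $\theta$ is at least $\nu'(u)$. Therefore,
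\[
2>\sum_u\left(1-\frac{\#\theta^{-1}(u)}T\right)\geq\sum_u\left(1-\frac1{\nu'(u)}\right)-\frac{\#H}T.
\]
Since $\#H/T<1/42$, Lemma \ref{euler} gives $\chi(\nu)\geq0$. The Riemann--Hurwitz formula for $\theta$ gives
\[
\sum_w(1-\lambda(w))=\sum_u\bigl(\#\theta^{-1}(u)-T/\nu(u)\bigr)=2-T\chi(\nu)\leq2.
\]
Comparing with \eqref{rhl}, we get $\sum_w(\lambda_n(w)-\lambda(w))\leq2d^{-n}$. If $\lambda(w)=0$, then $\Delta(w)=\lambda_n(w)$. So, by \eqref{del} and \eqref{low}, the sum of $\Delta(w)$ over these points is at most $2\eta+2d^{-n}$. Thus $\Delta\leq8d^{-12}\leq d^{-9}$ everywhere, and $F$ is special by Lemma \ref{gap}.
\end{proof}

\section{The lattice of factors of iterates}\label{lat}

From now on, $B$ is a fixed non-special function of degree $d\geq2$. Let $z_j$, $j\in\Z$, be transcendental elements related by $z_{j-1}=B(z_j)$. Put $K_j=\C(z_j)$ and $\K=\bigcup_jK_j$. Let $\sigma$ be the automorphism of $\K$ with $\sigma(z_j)=z_{j+1}$. For a subfield $L$ we write $L_j=\sigma^j(L)$.

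All the fields $L\subset\K$ considered below satisfy $\C\subsetneq L\subset K_j$ for some $j$, and so are rational by L\"uroth's theorem. The \emph{height} of $L$ is
\[
h(L)=j-\log_d[K_j:L].
\]
It does not depend on $j$, and $h(L_i)=h(L)+i$.

Let $\cL$ be the set of fields $L$ such that $K_{-b}\subset L\subset K_a$ for some integers $a,b$. It is closed under composita, finite intersections, and $\sigma^{\pm1}$. Let $a(L)$ and $b(L)$ be the least possible values of $a$ and $b$. The \emph{width} of $L$ is $\ell(L)=a(L)+b(L)\geq0$. It is not changed by $\sigma$.

\begin{theorem}\label{width}
Every $L\in\cL$ satisfies $\ell(L)\leq\log_2d+928$.
\end{theorem}

Call $Q=\C(q)\in\cL$ \emph{invariant} if $Q_{-1}\subset Q$. In this case $\sigma^{-1}(q)=F(q)$ for a function $F$ of degree $d$, which we call \emph{the function of $Q$}. Writing $q=U(z_j)$, we get $F\circ U=U\circ B$, so $F$ is non-special. The fields $Q_j$ exhaust $\K$, and $\K$, $\sigma$, $\cL$ could equally well be constructed from $F$.

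Suppose we are given an invariant field $Q$ and finitely many other fields, all containing a common field $E\neq\C$. They lie in $Q_n$ for some $n\geq12$. Let $\Phi$ be the function that expresses a generator of $E$ through $\sigma^n(q)$, and multiply its pseudometric by $d^{-h(E)}$. Then Lemma \ref{diam} and Theorem \ref{key} take the following form.
\begin{itemize}
\item[(D)] Every $L$-block has diameter at most $4d^{-h(L)}$.
\item[(B)] Every ball of radius $d^{-h(Q)-12}$ meets at most $2^{10}d$ of the $Q$-blocks.
\end{itemize}

We prove Theorem \ref{width} after three lemmas.

\begin{lemma}\label{M}
The intersection $M$ of all $L\in\cL$ with $h(L)\geq0$ is an invariant member of $\cL$, and $h(M)\geq-36$.
\end{lemma}

\begin{proof}
Take finitely many members of $\cL$ of non-negative height, with intersection $L$, and apply (B) to $Q=K_{-25}$. A \emph{move} replaces a point of $\Omega$ by a point in the same block of one of the chosen fields. By (D), a move has length at most $4$. Let $S_k(x)$ be the set of $Q$-blocks that can be reached from $x$ in at most $k$ moves. Its cardinality does not depend on $x$.

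Since $4\cdot2^{10}d\leq d^{13}$, we have $\#S_k(x)\leq2^{10}d$ for all $k\leq2^{10}d$. Hence $S_k(x)=S_{k+1}(x)$ for some $k$ and all $x$. If $y$ is one move away from $x$, then $S_k(y)\subset S_{k+1}(x)=S_k(x)$, and so $S_k(y)=S_k(x)$. Thus $S_k$ is constant on every $L$-block. Consequently $[LQ:L]\leq2^{10}d\leq d^{11}$, and $h(L)\geq-25-11$.

It follows that there is a smallest finite intersection, which is $M$. Finally, $M_{-1}$ is the intersection of all members of $\cL$ of height at least $-1$, so $M_{-1}\subset M$.
\end{proof}

\begin{lemma}\label{P}
If $L\in\cL$ and $h(L)<1$, then $LK_0$ lies in an invariant field $P$ with $h(P)\leq408$.
\end{lemma}

\begin{proof}
Let $L',L''\in\cL$, with $h(L'')\leq h(L')$ and $j=\lfloor h(L'')\rfloor$. Both fields contain $M_j$, so $[L'L'':L']\leq[L'':M_j]\leq d^{37}$. Thus, in general,
\begin{equation}\label{ultra}
h(L'L'')\leq\max\{h(L'),h(L'')\}+37.
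\end{equation}
Put $R=LK_0$ and $R^{(k)}=RR_{-1}\cdots R_{-k+1}$, so that $R^{(i+k)}=R^{(i)}\sigma^{-i}(R^{(k)})$. By \eqref{ultra}, $h(R)\leq38$, and doubling nine times gives $h(R^{(512)})\leq371$. Induction on $k$ now gives
\[
h(R^{(512k)})\leq\max\{371,\,408-512\}+37=408.
\]
The fields $R^{(k)}$ stabilize, since $R_{-k}\subset R$ for large $k$. Their union is the required $P$.
\end{proof}

\begin{lemma}\label{double}
If $Q,Q'$ are invariant and $Q\not\subset Q'_{k-1}$, then $[QQ':Q']\geq2^k$.
\end{lemma}

\begin{proof}
We may assume $k\geq1$. The fields $R^j=Q_{-j}Q'$ decrease with $j$ and eventually equal $Q'$. Since $R^{j+1}=\sigma^{-1}(R^j)Q'$, the sequence is constant as soon as two consecutive terms agree. By assumption $R^{k-1}\neq Q'$. Hence $R^0\supsetneq R^1\supsetneq\dots\supsetneq R^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{width}]
Applying a power of $\sigma$, we may assume that $0\leq h(L)<1$. Take $P$ from Lemma \ref{P}. Then $M\subset L\cap K_0$ and $LK_0\subset P$. With $a=a(L)$ and $b=b(L)$, it follows that $P\not\subset K_{a-1}$ and $K_0\not\subset M_{b-1}$.

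For $j\geq0$, put $D_j=[PM_j:M_j]$. Since $K_0M_j\subset K_j$, Lemma \ref{double} gives
\begin{equation}\label{lower}
D_j\geq[PK_j:K_j]\,[K_0M_j:M_j]\geq2^{a-j}2^{b-j}=2^{\ell(L)-2j}.
\end{equation}
Put $c=459$. Then $h(M_c)\geq h(P)+15$. By (D), an $M_c$-block has diameter at most $\frac12d^{-h(P)-12}$. It meets $D_c$ of the $P$-blocks, so (B) gives
\begin{equation}\label{upper}
D_c\leq2^{10}d.
\end{equation}
Hence $\ell(L)\leq\log_2d+10+2c$.
\end{proof}

\section{Fields of large width}

In this section $d$ is larger than a suitable absolute constant $d_0$, and all implied constants are absolute.

\begin{theorem}\label{sharp}
If $d\geq d_0$, then every $L\in\cL$ satisfies
\[
\ell(L)\leq\log_2d,\qquad[K_{a(L)}:L]\leq d^{\,\log_2d-1}.
\]
\end{theorem}

We keep the notation of the proof of Theorem \ref{width} and put $\alpha=2^{-2c-30}$. The first of the two lemmas below is a version, for reducible fiber products, of the principle in \cite[Theorem 2.17]{fin}.

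\begin{lemma}\label{dense}
Suppose that $\ell(L)\geq\log_2d-3$. Then there is an invariant field whose function $F$, for a suitable generator, satisfies $A\circ\theta=\theta\circ F$, where $\theta$ is one of $z^k$, $Z_k$, $T_k$. Moreover, $F$ takes at least $2\alpha d$ values on a generic fiber of $\theta$.
\end{lemma}

\begin{proof}
Consider the invariant fields
\[
Q=PM_c,\qquad M'=M_{c+12},\qquad S=Q\cap M'.
\]
Let $F$ and $A$ be the functions of $Q$ and $S$, and let $\theta$ express the generator of $S$ through that of $Q$. Then $A\circ\theta=\theta\circ F$. By \eqref{lower}, the number of values of $F$ on a generic fiber of $\theta$ is
\[
[Q_{-1}S:S]\geq[Q_{-1}M':M']=D_{c+13}\geq2\alpha d.
\]
Put $D=[Q:S]$ and $D'=[M':S]$. Since $M_c\subset S$, \eqref{lower} and \eqref{upper} give
\[
2\alpha d\leq D_{c+12}\leq D\leq D_c\leq2^{10}d,\qquad D/D'=D_c/d^{12}\leq2^{10}d^{-11}.
\]

Take $\Phi=A^{\circ n}$, corresponding to $S\subset S_n$, with $n\geq12$ and $QM'\subset S_n$. We use the pseudometric $\delta$ without rescaling. Form the bipartite graph in which a $Q$-block $v$ is joined to an $M'$-block $v'$ if they meet. It is connected, and every vertex is joined to the proportion $\beta=D_{c+12}/D\geq2^{-9}\alpha$ of the opposite side. On a shortest path, $Q$-blocks at distance four or more have no common neighbor, so the graph has diameter $O(1)$. By Lemma \ref{diam}, $\Omega$ has diameter $O(1/d)$. Averaging over all pairs of points, we get
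\[
\sum_u\E_{x,y}|1/m_u(x)-1/m_u(y)|=O(1/d).
\]
Choose the best $y$ for each $u$ and put $\nu_0(u)=m_u(y)$. Then
\begin{equation}\label{conc}
\sum_u\E_x|1/m_u(x)-1/\nu_0(u)|=O(1/d).
\end{equation}
Let $\nu(u)=\nu_0(u)$ if $\nu_0(u)\leq6$, and $\nu(u)=\infty$ otherwise. By \eqref{rh}, \eqref{conc}, and Lemma \ref{euler}, we have $\chi(\nu)\geq0$.

The extension $QM'/M'$ is given by a function of degree at most $D$. Call a pair $(u,v')$ \emph{bad} if the point over $u$ corresponding to $v'$ is a critical value of this function. There are at most $12D$ bad pairs with $m_u(v')\leq6$. If $(u,v')$ is not bad and $v$ meets $v'$, then $m_u(v\cap v')=m_u(v')$, and so $m_u(v)\mid m_u(v')$.

Let $\nu(u)<\infty$. By \eqref{conc}, $m_u(v')$ divides $\nu(u)$ for all but a proportion $O(1/d)$ of the blocks $v'$. So every $v$ meets such a block $v'$ for which $(u,v')$ is not bad. Therefore
\begin{equation}\label{div}
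m_u(v)\mid\nu(u)\quad\text{for every $Q$-block $v$}.
\end{equation}

Suppose that $\nu$ is finite everywhere. By \eqref{rh},
\[
\sum_u\sum_v\bigl(1/m_u(v)-1/\nu(u)\bigr)=2-D\chi(\nu).
\]
By \eqref{div}, each term on the left is $0$ or at least $1/6$. Since $D$ is large and $\chi(\nu)\in\frac1{60}\Z$, we conclude that $\chi(\nu)=0$ and that at most $12$ terms are non-zero. Thus every $v'$ meets a block $v$ with $m_u(v)=\nu(u)$. Hence $\nu(u)\mid m_u(v')$ unless $(u,v')$ is bad. It follows that the positive parts of the numbers $1/m_u(x)-1/\nu(u)$ contribute at most $12D/D'$ to the sum
\[
\sum_u\E_x\bigl(1/m_u(x)-1/\nu(u)\bigr)=2d^{-n}>0.
\]
Therefore $\sum_u\E_x|1/m_u(x)-1/\nu(u)|\leq24D/D'\leq d^{-9}$. Lemma \ref{gap} with $\lambda=1/\nu$ shows that $A$ is special, a contradiction.

So $\nu$ takes the value $\infty$. As $\chi(\nu)\geq0$, it has at most two singular points or has signature $\{2,2,\infty\}$. By \eqref{div}, $\theta$ is then a left factor of a Galois covering of the sphere by the sphere with cyclic or dihedral group. After a change of generators of $Q$ and $S$, it is $z^k$, $Z_k$, or $T_k$ (see \cite[Lemma 2.10]{fin}).
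\end{proof}

\begin{lemma}\label{class}
Let $F=z^pR(z^n)$ have degree $d\geq d_0$, where $R$ is non-constant, $R(0)\neq0,\infty$, and $n/\gcd(p,n)\geq\alpha d$. Assume that, for every $s\geq2$, the function $F$ is not an $s$th power in $\C(z)$ and $R\notin\C(z^s)$. Then every right factor $U$ of an iterate of $F$ either lies in $\C(F)$ or generates a field $\C(z^s)$ with $s\mid n$.
\end{lemma}

\begin{proof}
Put $H=z^pR(z)^n$, so that $H\circ z^n=z^n\circ F$. Let $k\geq1$ be the number of distinct zeros and poles of $R$ in $\C^*$. Counting zeros and poles of $F$, we get $n\leq d$ and $nk\leq2d$. Hence $\gcd(p,n)\leq1/\alpha$ and $k\leq2/\alpha$.

Since $n\nmid p$, both $0$ and $\infty$ are zeros or poles of $H$. So the form $dH/H$ has $k+2$ simple poles and $k$ zeros, counted with multiplicity. These zeros are the critical points of $H$ with values in $\C^*$, and the local degrees at them add up to at most $2k$. The critical points of $F$ over $\C^*$ are their $n$th roots, and a fiber of $F$ contains at most $\gcd(p,n)$ roots of each. Thus, in any fiber of $F$ or $H$ over $\C^*$, the local degrees at the critical points add up to at most $\kappa=4/\alpha^2$.

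\smallskip\noindent\emph{Step 1: if $F=Y\circ W$ and $\deg Y\geq2$, then $\deg W\leq\kappa$.}
As $F$ is not a power, $Y$ has a critical value in $\C^*$. Over it, the local degrees at the critical points of $F$ add up to at least $2\deg W$.

\smallskip
Call the lines $y=\xi x$ with $\xi\in\U_n$ \emph{trivial}. For an irreducible curve $\Gamma$, let $g(\Gamma)$ be its geometric genus and $e(\Gamma)$ the degree of $x$ on it. On all the curves below, $x$ and $y$ have the same degree.

\smallskip\noindent\emph{Step 2: a non-trivial component $\Gamma$ of $F(y)=\zeta F(x)$, where $\zeta\in\U_n$, satisfies}
\begin{equation}\label{genus}
2g(\Gamma)-2\geq(n/2-2)\,e(\Gamma).
\end{equation}
Put $X=x^n$ and $Y=y^n$. Let $\bar\Gamma$ be the smooth curve with function field $\C(X,Y)$, and $\bar e$ the degree of $X$ on it. The equality $H(X)=H(Y)$ means that
\[
(Y/X)^p=(R(X)/R(Y))^n.
\]
So the divisor of $Y/X$ is divisible by $n/\gcd(p,n)$. If $Y/X$ were constant, $\Gamma$ would be a line $y=\xi x$ with $R(\xi^nz)=R(z)$, and hence trivial by the assumption on $R$. Therefore $2\bar e\geq\alpha d$, and we may assume that $\bar e\geq2\kappa$.

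Fix a critical point $Y_0$ of $H$ with $H(Y_0)\in\C^*$. Over a generic value of $Y$ near $Y_0$, the curve $\bar\Gamma$ has $\bar e$ points with distinct coordinates $X$, and at most $\kappa$ of these coordinates are near critical points of $H$. Consider the points $\omega\in\bar\Gamma$ such that $Y(\omega)=Y_0$ and $X(\omega)$ is not critical for $H$. For them we thus have $\sum\deg_\omega Y\geq\bar e/2$. At each of them, $X(\omega)\in\C^*$ and $\deg_\omega X\geq2\deg_\omega Y$. So the ramification divisor of $X$ on $\bar\Gamma$ has degree at least $\bar e/2$ over $\C^*$.

The map $\Gamma\to\bar\Gamma$ has degree $ne(\Gamma)/\bar e$, and $z^n$ is unramified over $\C^*$. Hence the ramification divisor of $x$ on the normalization of $\Gamma$ has degree at least $ne(\Gamma)/2$. This proves \eqref{genus}.

\smallskip\noindent\emph{Step 3.}
If all components of $U(x)=U(y)$ are trivial, then $\C(U)=\C(z^s)$ with $s\mid n$. Otherwise let $\Gamma'$ be a non-trivial component, and $e'=e(\Gamma')$. Some iterate of $(F,F)$ maps $\Gamma'$ to the diagonal. Let $j\geq1$ be minimal such that the $j$th image of $\Gamma'$ is trivial, and let $\Gamma$ be the $(j-1)$st image. Step 2 applies to $\Gamma$, and the map $\Gamma'\to\Gamma$ has degree $d^{j-1}e'/e(\Gamma)$. Since $\Gamma'$ has bidegree $(e',e')$, we get
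\[
2(e'-1)^2-2\geq2g(\Gamma')-2\geq d^{j-1}e'(n/2-2).
\]
So $e'>d^{j-1}(n/4-1)$.

For generic $x$, the $e'$ points $y$ with $(x,y)\in\Gamma'$ have the same image under $U$ and the same image under $F^{\circ j}$. Hence $F$ takes at most $d^{j-1}$ values on them, and more than $n/4-1>\kappa$ of them lie in one fiber of $F$. A generator $W$ of $\C(U,F)$ therefore has degree greater than $\kappa$. By Step 1, $\C(W)=\C(F)$, that is, $U\in\C(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Since $[K_{a(L)}:L]\leq d^{\ell(L)}$, we may assume that $\ell(L)\geq\log_2d-3$. Take $F$ and $\theta$ from Lemma \ref{dense}.

If $\theta$ is $z^k$ or $Z_k$, then $F\circ g=\varphi(g)\circ F$ for an endomorphism $\varphi$ of the deck group of $\theta$, whose image has at least $2\alpha d$ elements. The image of a generating rotation has order at least $\alpha d>2$, and so is a rotation. Hence
\begin{equation}\label{cyc}
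F=z^pR(z^n),\qquad R(0)\neq0,\infty,\qquad n/\gcd(p,n)\geq\alpha d,
\end{equation}
with $n=k$.

Let now $\theta=T_k$, and let $y$ be an algebraic function of $z$ with $Z_1(y)=F(Z_1(z))$. For each $\zeta\in\U_k$ there is $\zeta'\in\U_k$ with $F(Z_1(\zeta z))=Z_1(\zeta'y)$. Since $F$ takes more than two values on a generic fiber of $T_k$, some $\zeta'$ differs from $\pm1$. Then $y$ is a linear combination of $Z_1(y)$ and $Z_1(\zeta'y)$, so $y=\hat F(z)$ is rational. We have
\[
Z_1\circ\hat F=F\circ Z_1,\qquad Z_k\circ\hat F=A\circ Z_k.
\]
Thus $\hat F$ is non-special, and it has the form \eqref{cyc} by the previous case. Moreover, $\hat F(1/z)=\hat F(z)^{\pm1}$. The sign is minus, because $\varphi(1/z)$ must invert a rotation of order greater than two.

Construct $\hat\K$ and $\hat\cL$ from $\hat F$, with generators $\hat z_j$. Then $\K$ is identified with the fixed field of the involution $\hat z_j\mapsto1/\hat z_j$. For $N\in\cL$, the field $\hat N=N(\hat z_{-j})$ is a quadratic extension of $N$ independent of large $j$, and $\hat N\cap\K=N$. So $N\mapsto\hat N$ embeds $\cL$ into $\hat\cL$, commutes with $\sigma$, and preserves inclusions in both directions as well as degrees.

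In all cases it is therefore enough to prove the following. Suppose that the function of some invariant field has the form \eqref{cyc}. Then for any two members $K,L$ of the lattice there are $a,b$ with
\begin{equation}\label{goal}
K_{-b}\subset L\subset K_a,\qquad2^{a+b}\leq d,\qquad[K_a:L]\leq d^{\,\log_2d-1}.
\end{equation}

In \eqref{cyc}, $R$ is non-constant because $F$ is non-special, and so $n\leq d$. Choose an invariant field $\C(q)$, its generator $q$, and a representation \eqref{cyc} with the largest possible $n$. Put $q_j=\sigma^j(q)$. By maximality, $R\notin\C(z^s)$ for $s\geq2$. If $F=F_1^s$ with $s\geq2$, then $F_1=z^{p/s}R_1(z^n)$ for some $R_1$. The field $\C(F_1(q_1))$ is then invariant, with function $F_1(z^s)=z^pR_1(z^{ns})$. This also contradicts maximality.

So Lemma \ref{class} applies, and every member of the lattice has the form $\C(q_j^s)$ with $s\mid n$. We have $F^{\circ i}(\xi z)=\xi^{p^i}F^{\circ i}(z)$ for $\xi\in\U_n$. Hence, for $i\geq0$, the element $q_{j-i}^{s'}$ lies in $\C(q_j^s)$ if and only if $s\mid p^is'$. In particular, since a member of the lattice contains some $q_{j-i}$, the corresponding $s$ divides a power of $p$.

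Applying powers of $\sigma$, we may assume that $K=\C(q^{s_0})$ and $L=\C(q^s)$. Put $g=\gcd(s,s_0)$. Let $a$ and $b$ be the numbers of prime factors of $s_0/g$ and $s/g$, counted with multiplicity. Then $s_0\mid p^as$ and $s\mid p^bs_0$, so $K_{-b}\subset L\subset K_a$. Further,
\[
2^{a+b}\leq ss_0/g\leq n\leq d,
\]
and
\[
[K_a:L]=d^a\,\frac s{s_0}\leq d^a\,\frac{ss_0/g}{(s_0/g)^2}\leq d\left(\frac d4\right)^a\leq d\left(\frac d4\right)^{\log_2d}=d^{\,\log_2d-1}.
\]
This proves \eqref{goal}.
\end{proof}

\section{Decompositions, semiconjugacies, and commuting functions}

We now prove the upper bounds in the three theorems. Their sharpness is shown in the examples at the end.

\begin{proof}[Proof of Theorem \ref{main2}]
Put $L=\C(U(z_0))$. Then $K_{-n}\subset L\subset K_0$, so $a=a(L)\leq0$ and $b=b(L)\leq n$. Define $U'$ and $V'$ by $U(z_0)=U'(z_a)$ and $z_{-b}=V'(U(z_0))$. The required equalities hold with $i=n-b$, $j=-a$, and $k=\ell(L)$. It remains to apply Theorems \ref{width} and \ref{sharp}.
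\end{proof}

Let $X$ satisfy \eqref{semin}, and put $\Lambda=\C(X(z_0))$. Then $\Lambda_{-n}\subset\Lambda$. As $j\to\infty$, the fields $\Lambda K_{-j}$ decrease and stabilize at a field $L=\C(U(z_0))\in\cL$. We write $X=X'\circ U$.

\begin{lemma}\label{prim}
In this notation, $\deg X'\leq2^{10}d$ and $\deg X'\leq2^{928}d/2^{\ell(L)}$.
\end{lemma}

\begin{proof}
Let $P$ and $D_c$ be attached to $L$ as in the proof of Theorem \ref{width}. Choose $k$ so large that $\Lambda'=\Lambda_{nk}$ has height at least $h(M_c)$, and $j$ so large that $K_{-j}\subset M$. The fields $\Lambda'$, $K_{-j}$, $M_c$, $P$ all contain $\Lambda_{-ni}$ for large $i$, so (D) and (B) apply to them.

The $\Lambda'$-block of a point $x$ meets $[\Lambda'K_{-j}:\Lambda']\geq\deg X'$ of the $K_{-j}$-blocks. Choose a point in each of these intersections. The $M_c$-block of each chosen point meets $D_c$ of the $P$-blocks, all lying in the $K_{-j}$-block of that point. So at least $D_c\deg X'$ distinct $P$-blocks come within distance $8d^{-h(M_c)}\leq d^{-h(P)-12}$ of $x$. By (B), $D_c\deg X'\leq2^{10}d$. Now use $D_c\geq1$ and \eqref{lower}.
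\end{proof}

Let $F$ be non-special. Call $Y$ \emph{$F$-primitive} if $Y$ is a semiconjugacy from some iterate of $F$ and $\C(Y,F^{\circ k})=\C(z)$ for all $k$. By Lemma \ref{prim} applied to $F$, such a function has degree at most $2^{10}\deg F$.

To count these functions, we use the following results from \cite{fin}. Let $Y$ be $F$-primitive with $\deg Y\geq2$, and let $\cO=\cO_1^Y$ be the orbifold associated with $Y$ on its source.
\begin{itemize}
\item[(i)] We have $\chi(\cO)>0$, the composition $Y\circ\theta_{\cO}$ with the universal covering of $\cO$ is Galois, and some iterate of $F$ is a minimal holomorphic self-map of $\cO$ (Section 2.2, Theorems 2.19 and 4.4).
\item[(ii)] Either $\deg Y\leq60$, or $Y$ is $z^k$, $Z_k$, or $T_k$ up to M\"obius transformations on both sides (Lemma 2.8).
\item[(iii)] The singular points of $\cO$ are among those of an orbifold $\cO_0^F$ of non-negative Euler characteristic, which depends only on $F$ (Theorem 2.6 and Proposition 2.2).
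\item[(iv)] A minimal holomorphic self-map of $\cO$ of degree at least two lifts through $\theta_{\cO}$ to a rational function that induces an automorphism of the deck group $\Gamma_{\cO}$ (Proposition 2.1 and Theorem 2.20).
\end{itemize}

\begin{lemma}\label{count}
If $F$ is non-special of degree $q\geq2$, then there are at most $\exp(O(\log^2q))$ $F$-primitive functions, up to the change $Y\to\mu\circ Y$.
\end{lemma}

\begin{proof}
By (ii) and (iii), $\cO$ has bounded weights, and its singular points lie in a fixed set of at most four points. So only boundedly many orbifolds $\cO$ occur. Fix one of them. By (i) and (iv), there are $n$ and $\hat F$ such that $F^{\circ n}\circ\theta_{\cO}=\theta_{\cO}\circ\hat F$, and $\hat F$ induces an automorphism of $\Gamma_{\cO}$.

Let $Y$ be $F$-primitive with $\cO_1^Y=\cO$, and let $\Gamma_Y\supset\Gamma_{\cO}$ be the deck group of $Y\circ\theta_{\cO}$. This covering is a semiconjugacy from some $\hat F^{\circ k}$. Hence $\hat F^{\circ k}\circ g=\varphi(g)\circ\hat F^{\circ k}$ for an endomorphism $\varphi$ of $\Gamma_Y$. If $\varphi(g)=1$, then $\theta_{\cO}\circ g$ and $\theta_{\cO}$ have the same compositions with $Y$ and with $F^{\circ nk}$. By primitivity, $g\in\Gamma_{\cO}$, and so $g=1$. Thus $\varphi$ is an automorphism, and $\Gamma_Y$ commutes with an iterate of $\hat F$.

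Consequently, any finitely many groups $\Gamma_Y$ lie in the finite group $\Gamma$ of all M\"obius transformations commuting with a suitable iterate $\hat F^{\circ k}$. Write the quotient map by $\Gamma$ as $Y^*\circ\theta_{\cO}$. Then $Y^*$ is a semiconjugacy from $F^{\circ nk}$. It is $F$-primitive: if $g\in\Gamma$ and
\[
F^{\circ nkj}\circ\theta_{\cO}\circ g=F^{\circ nkj}\circ\theta_{\cO},
\]
then $\theta_{\cO}\circ g\circ\hat F^{\circ kj}=\theta_{\cO}\circ\hat F^{\circ kj}$, and so $g\in\Gamma_{\cO}$. Hence $\deg Y^*\leq2^{10}q$. All the chosen $Y$ are right factors of $Y^*$, and $Y^*$ has at most $\exp(O(\log^2q))$ right factors up to the change $Y\to\mu\circ Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The function $\mu\circ X\circ B^{\circ k}$ satisfies \eqref{semin} for some $A$ if and only if $X$ does. So it is enough to bound the degrees and the number of the solutions $X\notin\C(B)$, up to the change $X\to\mu\circ X$. Write $X=X'\circ U$ as above. Then $U\notin\C(B)$, so $a(L)=0$ and $U$ is a right factor of $B^{\circ\ell(L)}$.

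If $d<d_0$, then $\deg X$ is bounded by Theorem \ref{width} and Lemma \ref{prim}. Let $d\geq d_0$. If $\ell(L)<\log_2d-3$, then $\deg X\leq2^{10}d^{\ell(L)+1}\leq2^{10}d^{\,\log_2d-2}$. Otherwise $\deg X'\leq2^{931}$ by Lemma \ref{prim}, and $\deg U\leq d^{\,\log_2d-1}$ by Theorem \ref{sharp}. This proves the bound for the degrees.

Put $N=\lfloor\log_2d\rfloor+928$. Then $B^{\circ N}=V\circ U$ for some $V$, which leaves $\exp(O(\log^4d))$ possibilities for $U$. The function $F=U\circ V$ is non-special of degree $d^N$, and $X'$ is a semiconjugacy from $F^{\circ n}$. For every $k$ and all large $j$ we have $\Lambda L_{-Nk}\supset\Lambda K_{-j}=L$, which means that $\C(X',F^{\circ k})=\C(z)$. So $X'$ is $F$-primitive. By Lemma \ref{count}, there are $\exp(O(\log^4d))$ possibilities for $X'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $\fG$ be the group of $\C$-automorphisms of $\K$ that preserve $\cL$ and commute with some $\sigma^n$, $n\geq1$. Suppose that $X$ commutes with $B^{\circ n}$. The formulas $\tau_X(z_{nj})=X(z_{nj})$, $j\in\Z$, define an endomorphism of $\K$ commuting with $\sigma^n$. By Ritt's theorem \cite{Ri}, either $\deg X=1$ or $X$ and $B$ have a common iterate. In both cases $\tau_X\in\fG$.

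If $\tau_X=\sigma^{-k}\tau_Y$ with $k\geq0$, then $X=Y\circ B^{\circ k}$. Also, $Y\circ B$ commutes with $B^{\circ n}$ if and only if $Y$ does. It therefore suffices to bound the index of $\langle\sigma\rangle$ in $\fG$.

Every $\tau\in\fG$ shifts all heights by a constant $h(\tau)$, and $d^{h(\tau)}$ is rational. By Theorem \ref{width}, $\sigma$ has finitely many orbits on $\cL$. Hence $h(\fG)=\frac1m\Z$ for some $m$, and $d=d_1^m$ for an integer $d_1$. The index in question equals $m\,\#\fG_0$, where $\fG_0=\ker h$. Choose $\tau_1$ with $h(\tau_1)=1/m$.

Let $Q$ be the compositum of the fields $\tau(K_0)$ with $h(\tau)\leq0$. By Theorem \ref{width}, all but finitely many of these fields lie in $K_0$, so $Q\in\cL$. The field $Q=\C(q)$ is invariant and stable under $\fG_0$. Also, $\tau_1^{-1}(q)=F_1(q)$ for a function $F_1$ of degree $d_1$. The group $\fG_0$ acts on $Q$ by M\"obius transformations, and this action is faithful because each element commutes with a power of $\sigma$.

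Take any $n$ such that $\tau_1$ commutes with $\sigma^n$, and let $\Gamma\subset\fG_0$ be the subgroup of elements commuting with $\sigma^n$. These subgroups form a directed family with union $\fG_0$. The group $\Gamma$ is finite, since it commutes with an iterate of the function of $Q$. As $\tau_1^{mn}\sigma^{-n}\in\Gamma$, a power of $\tau_1$ is a power of $\sigma$, and so $F_1$ is non-special. Since $\tau_1$ normalizes $\Gamma$, we have $F_1\circ g=\varphi(g)\circ F_1$ for an automorphism $\varphi$ of $\Gamma$.

If $\#\Gamma>60$, then $\Gamma$ is cyclic of order $k$ or dihedral of order $2k$. In a suitable coordinate, $F_1=z^pR(z^k)$ with $\gcd(p,k)=1$, $R(0)\neq0,\infty$, and $R$ non-constant. Hence $k\leq d_1$. In the dihedral case, $F_1(z)F_1(1/z)$ is constant. Then $F_1$ has at least $k$ zeros and at least $k$ poles in $\C^*$, besides a zero or pole at $0$, and so $k\leq d_1-1$. Thus $\#\fG_0\leq\max\{60,2d_1-2\}$. Finally, $m\leq\log_2d$ and $m(d_1-1)\leq d-1$.
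\end{proof}

\begin{example}\label{ex1}
This example is modeled on the polynomial ones in \cite{ZM}. Let $d=2^m\geq4$ and
\[
B=\frac{z^d+1}{z^2},\qquad\tilde B=\frac{(z+1)^d}{z^2},
\]
so that $\tilde B\circ z^d=z^d\circ B$. The point $\infty$ is a superattracting, non-exceptional fixed point of $B$. Hence $B$ and $\tilde B$ are non-special. For $\zeta\in\U_d$ we have $B^{\circ k}(\zeta z)=\zeta^{(-2)^k}B^{\circ k}(z)$. So $z^d$ is a right factor of $B^{\circ k}$ if and only if $k\geq m$. In particular, $z^d\notin\C(B)$, and the decomposition $B^{\circ m}=V\circ z^d$ requires $k\geq\log_2d$ in Theorem \ref{main2}.

Further, $V\circ\tilde B\circ z^d=B^{\circ(m+1)}=B\circ V\circ z^d$, so that $B\circ V=V\circ\tilde B$. If $V=V_1\circ\tilde B$, then $B^{\circ(m-1)}=V_1\circ z^d$, which is impossible. Thus $V$ is a semiconjugacy from $\tilde B$ that does not lie in $\C(\tilde B)$, and $\deg V=d^{\,\log_2d-1}$. This proves the last assertion of Theorem \ref{main1}.
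\end{example}

\begin{example}\label{ex2}
The function $B=(z^2-1)/(z^2+1)$ has the non-exceptional superattracting cycle $\{0,-1\}$, and so is non-special. We have
\[
B(i/z)=-1/B(z),\qquad B^{\circ2}(i/z)=-B^{\circ2}(z),\qquad B^{\circ3}(i/z)=B^{\circ3}(z).
\]
Hence $U=z+i/z$ is a right factor of $B^{\circ3}$ but not of $B^{\circ2}$, and $U\notin\C(B)$. So the polynomial bound $\log_2(d+2)$ fails for rational functions of degree two.
\end{example}

\begin{example}\label{ex3}
The function $B=z(2z^{d-1}+1)/(z^{d-1}+2)$ has multiplier $1/2$ at $0$, and so is non-special. It commutes with the $2d-2$ transformations $\zeta z^{\pm1}$, $\zeta\in\U_{d-1}$. Since $2d-2\geq60\log_2d$ for $d\geq256$, the bound in Theorem \ref{main3} is attained for all such $d$.
\end{example}

\end{document}
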